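\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsfonts,fullpage}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\Z}{{\mathbb Z}}\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\M}{{\mathcal M}}\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}\newcommand{\cO}{{\mathcal O}}
\newcommand{\ba}{\boldsymbol{a}}\newcommand{\bp}{\boldsymbol{p}}
\newcommand{\bt}{\boldsymbol{t}}
\newcommand{\Ev}{\operatorname{Ev}}\newcommand{\cro}{\operatorname{cr}}
\newcommand{\sign}{\operatorname{sign}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\proofend}{\hfill$\Box$\bigskip}

\begin{document}
\title{Refined Welschinger invariants and\\ rational curves with only real nodes}
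\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a polynomial refinement of Welschinger's count of real rational curves through a fixed real configuration of points. The points lie on the boundary of an arbitrary toric surface, or on a smooth plane cubic with connected real part. The constant term of the invariant is the Welschinger number, while its coefficients of top degree are invariants in which every curve has a positive weight. As a consequence, through any generic $3d-1$ real points of such a cubic there passes a real rational curve of degree $d$ all of whose nodes are real and have real branches. The same holds for the coordinate triangle. We also show that Mikhalkin's quantum index invariant, and hence the Block-G\"ottsche invariant with boundary constraints, admits a second variable.
\end{abstract}

{\it MSC-2020}: 14N10, 14P25, 14T90

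\section*{Introduction}

Welschinger \cite{We} discovered that the number of real rational curves through a generic real configuration of points does not depend on the configuration, once each curve is given the sign $(-1)^{s}$, where $s$ is the number of its solitary nodes. This is the main source of existence theorems for real curves \cite{IKS}. On the tropical side, the Welschinger number is just one value of the polynomial invariant of Block and G\"ottsche \cite{BG,IM}, which was extended to descendant constraints by G\"ottsche and Schroeter \cite{GS} and by Blechman and Shustin \cite{BS}. These refinements encode higher genus logarithmic Gromov-Witten invariants \cite{Bo,KSU}. The question of their meaning for real curves is raised in \cite{BS}.

The model for an answer is due to Mikhalkin \cite{Mi}. He places the constraints on the toric boundary and sorts real curves by the quantum index. For a rational curve with real ends, this index is a function of the cyclic order of the ends, and it is the same function that enters the vertex multiplicities of \cite{BS}. The resulting count is invariant after summation over all sign changes of the constraints. For a single configuration it is in general not invariant, as pointed out in \cite{Mi}. Related invariants of genus one and two were found by Itenberg and Shustin \cite{IS}. It is natural to ask whether Welschinger's count itself, taken for one configuration, has a polynomial refinement, and whether such a refinement detects real curves that signs cannot detect.

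{\bf The main result} of this paper, Theorem \ref{tmain} in Section \ref{sinv}, answers both questions for constraints on an anticanonical curve $E$. The real part of $E$ cuts the real surface into discs, and a real curve leaves a chord diagram in each disc. We attach an explicit polynomial to every chord diagram, and we prove that the signed sum of the products of these polynomials is invariant. Its degree is at most the number $\delta$ of nodes of the counted curves. In degree $\delta$ all contributions are {\it positive} (Corollary \ref{cpos}). They come only from curves whose nodes are all {\it hyperbolic}, that is, real with two real branches.

No cancellation is possible in such an invariant, so one curve found for one configuration forces a curve for every generic configuration in the same deformation class. In this way we obtain the following in Theorem \ref{texist}, for every $d$ and $\delta=\frac{(d-1)(d-2)}2$.
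\begin{itemize}
\item Any generic $3d-1$ real points of a smooth cubic with connected real part lie on a real rational curve of degree $d$ with $\delta$ hyperbolic nodes. Up to $d$ pairs of conjugate points may be allowed.
\item The same is true for every generic configuration of real points on the coordinate triangle that satisfies the Menelaus relation.
\item If the latter points avoid the boundary of the positive quadrant, the numbers of nodes in the other three quadrants can be prescribed arbitrarily.
\end{itemize}
For cubics the first statement follows from the Degtyarev-Kharlamov count \cite{DK}. For $d\ge4$ we know of no earlier result of this kind: a Welschinger sign does not distinguish two hyperbolic nodes from two solitary or two conjugate ones. The closest analogue is the theorem of Kenyon and Okounkov \cite{KO}, by which the configurations in the third statement lie on a rational Harnack curve, whose nodes are all solitary. In Section \ref{sq} we show that a variant of our weight is compatible with the quantum index.

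The proof has two parts. The geometric part shows that the chord diagrams change across a wall by the Goldman bracket \cite{Go}. That boundary bubbling is governed by this bracket is a known principle in symplectic topology (see \cite{CL}), and our analysis of signs adapts that of \cite{We}. The combinatorial part produces a function that vanishes on all brackets, by exponentiating certain uncrossing operators. These operators were suggested by the uncrossing order on matchings \cite{La} and by the Chevalley rule for positroid varieties \cite{KLS}; no result of these papers is used.

The hypothesis that all points lie on $E$ is essential to our argument. We prove nothing about points in general position in the plane beyond what follows by a small perturbation, and we do not treat positive genus or descendant constraints. It would be interesting to know whether Theorem \ref{texist}(1) holds for arbitrary generic real points of the plane.

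\section{Real rational curves with boundary constraints}

\subsection{Curves and constraints}\label{sset}

We treat two situations simultaneously.
\begin{itemize}
\item[(T)] $\Delta=(\ba_1,...,\ba_m)$ is a sequence of primitive vectors in $\Z^2$ that span $\R^2$ and sum to zero. The surface $X$ is the complete toric surface with rays $\R_{\ge0}\ba_j$ and the standard real structure. Its toric boundary is $E$, and $E_j\subset E$ is the orbit corresponding to $\ba_j$. We consider the curves
$$f(z)=c\prod_j(z-z_j)^{\ba_j},\qquad c\in(\C^*)^2\ ,$$
with distinct $z_j$. Their arithmetic genus $\delta$ is the number of interior lattice points of the Newton polygon.
\item[(C)] $X=\PP^2$, and $E$ is a smooth real cubic with connected real part. We put $m=3d$, $E_j=E$ and $\delta=\frac{(d-1)(d-2)}2$, and we consider maps $f:\PP^1\to X$ of degree $d$ with $f^*E=z_1+...+z_m$.
\end{itemize}
Fix a real $2$-form $\Omega$ with simple poles along $E$ and without zeros or poles on $X\setminus E$. In case (T) take $\Omega=d\log x\wedge d\log y$. Near a point of $E_j$ we can write $\Omega=d\zeta_j\wedge d\log\eta$, where $\eta=0$ is a local equation of $E$. The restriction of $\zeta_j$ to $E_j$ is a local coordinate, defined up to an additive constant.

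The points $p_j=f(z_j)\in E_j$ satisfy the {\it Menelaus relation}. In case (C) it reads $\sum p_j=0$ in the group $E$, with the origin at a real flex. In case (T), let $\mu_j$ be the value at $p_j$ of the monomial $\chi_{\ba_j}$, where $\chi_{(\alpha,\beta)}=x^{-\beta}y^{\alpha}$. Then the relation reads
$$\prod_j\mu_j=(-1)^{\sum_{j<k}\ba_j\wedge\ba_k}=(-1)^m\ .$$
In both cases it is locally of the form $\sum\zeta_j={\rm const}$.

Denote by $B$ the variety of sequences $\bp=(p_1,...,p_m)$ of {\it distinct} points $p_j\in E_j$ that satisfy the Menelaus relation. It is smooth of dimension $m-1$. Fix an involution $\iota$ of $\{1,...,m\}$ that has a fixed point and, in case (T), preserves the vectors $\ba_j$. Let $\R B$ be the manifold of configurations with $p_{\iota(j)}=\overline{p_j}$ for all $j$.

A proper nonempty subset $I\subset\{1,...,m\}$ is called {\it balanced} if $\ba_I:=\sum_{j\in I}\ba_j$ vanishes in case (T), and if $3$ divides $|I|$ in case (C). The {\it wall} $B_I=B_{I^c}\subset B$ consists of the configurations for which $(p_j)_{j\in I}$ satisfies its own Menelaus relation. Locally it is given by
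\begin{equation}\eps:=\sum_{j\in I}\zeta_j-{\rm const}=0\ .\label{eeps}\end{equation}
Hence walls are smooth hypersurfaces, and the walls of different splittings $\{I,I^c\}$ are transversal.

\subsection{Moduli spaces and the evaluation map}

Let $\M$ be the space of isomorphism classes of marked curves $(f;z_1,...,z_m)$ as above with $(f(z_j))_j\in B$. Let $\oM\supset\M$ be the space of stable marked maps of genus zero with the same behavior along $E$; in particular, all nodes of the source are mapped to $X\setminus E$. Let $\Ev:\oM\to B$ be the evaluation map. Since the points $p_j$ are distinct, such a map is birational onto its image on the non-contracted components, and it has no automorphisms.

\begin{lemma}\label{lproper}
The space $\oM$ is smooth of dimension $m-1$, and the smoothing parameters of the nodes are part of a local coordinate system. The map $\Ev$ is proper. Each node of a curve $f\in\oM$ splits the labels into balanced sets $I,I^c$ with $\Ev(f)\in B_I$, and different nodes give different splittings.
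\end{lemma}

{\bf Proof.} In case (C), no rational curve dominates $E$. Hence every genus zero stable map to $\PP^2$ cuts a divisor on $E$. If this divisor is reduced, no node or contracted component is mapped to $E$. So $\oM$ is an unramified cover of the open subset of $\overline M_{0,0}(\PP^2,d)$ where the divisor is reduced, and the assertions follow from the standard properties of that space \cite{FP}.

In case (T), $\oM$ is open in a $(\C^*)^2$-torsor over the open subset of $\overline M_{0,m}$ where all nodes give balanced splittings. Only properness requires a proof. Take a family in $\M$ over a punctured disc whose configurations converge in $B$. After a base change, let $\Gamma$ be the dual tree of the stable limit of the marked source curves. For a vertex $V$ of $\Gamma$, let $h(V)\in\Q^2$ be the order of $(x,y)\circ f$ along the corresponding component. Then $h$ is a tropical curve: the $j$-th end has slope $\ba_j$, and an edge leading towards the ends in $I$ has slope $\ba_I$. Since $\mu_j$ has a finite nonzero limit, $\ba_j\wedge h=0$ on the $j$-th end. Summing over $j\in I$, we see that every slope at a vertex $V$ has zero wedge product with $h(V)$.

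Suppose that $h$ is nonzero at some vertex. Choose $V$ with maximal $\|h(V)\|$, and let $\ba$ be the primitive vector in the direction of $h(V)$. Let $\Gamma'\ni V$ be the maximal subtree formed by edges of slope zero. The bounded edges leaving $\Gamma'$ have slopes that are negative multiples of $\ba$, and the ends attached to $\Gamma'$ have slopes $\pm\ba$. The limit of $\chi_{\ba}\circ f$ has no zeros or poles on the components in $\Gamma'$, so it is constant there. As the limit points $p_j$ are distinct, at most one end attached to $\Gamma'$ has slope $\ba$. By the balancing condition, at most two edges or ends leave $\Gamma'$, which contradicts stability. Thus $h$ vanishes at all vertices, all splittings are balanced, and the family has a limit in $\oM$.
\proofend

A point of the real locus $\R\M$ over $\R B$ is a real map $f:\PP^1\to X$ with $z_{\iota(j)}=\overline{z_j}$. If $f$ is an immersion, its {\it Welschinger sign} is $w(f)=(-1)^{s(f)}$, where $s(f)$ is the intersection number modulo $2$ of $f(\{\im z>0\})$ with $\R X$. For a nodal curve, $s(f)$ is the parity of the number of solitary nodes.

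\begin{lemma}\label{lor}
The map $\Ev$ is \'etale at $f\in\M$ if and only if $f$ is an immersion. In real local coordinates near any $f_0\in\R\M$, the product $w(f)\cdot\sign\det d\Ev(f)$ takes the same value at all real immersions $f$.
\end{lemma}

{\bf Proof.} Put $Z=\sum z_j$, and let $\cN$ be the cokernel of $df:T_{\PP^1}(-Z)\to f^*T_X(-\log E)$. It is a quotient of a trivial bundle in case (T), and of $f^*T_{\PP^2}$ in case (C). So $H^1(\cN)=0$ and $T_f\M=H^0(\cN)$. The residues at the points $z_j$ and the coordinates $\zeta_j$ identify $H^0(K_{\PP^1}(Z))$ with the tangent space of $B$. Under these identifications, $d\Ev$ is induced by
$$\cN\to K_{\PP^1}(Z),\qquad \xi\mapsto\Omega(\xi,df)\ .$$
This sheaf map is an isomorphism away from the critical points of $f$. Near a critical point, where $f=(x(u),y(u))$ in local coordinates, its cokernel is $\cO/(x',y')$.

Apply this to the universal curve $\pi$ over a neighborhood of $f_0$. The kernel of the sheaf map has finite support over the base, and $R^1\pi_*$ vanishes on $\cN$ and on its quotients. Hence the cokernel of $d\Ev$ is the direct sum of the modules $\pi_*(\cO/(x',y'))$ over the critical points of $f_0$. Choose the coordinates so that $y'\not\equiv0$ for $f_0$. Each summand is then the cokernel of multiplication by $x'$ on the free module $\pi_*(\cO/(y'))$. Comparing Fitting ideals, we get
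\begin{equation}\det d\Ev={\rm unit}\cdot\prod_iR_i,\qquad R_i=\prod_{y'(u)=0}x'(u)\ .\label{eres}\end{equation}
Here $i$ labels the critical points of $f_0$, and $u$ runs over the zeros of $y'$ near the $i$-th point, with multiplicities. This proves the first assertion.

Now let $f_0$ and $f$ be real, and choose the coordinates compatibly with conjugation. Conjugate critical points give a positive factor in (\ref{eres}). At a real critical point $u=0$, take a disc $|u|\le\rho$ on which $f_0$ is injective and its derivative $y'$ vanishes only at $0$. The map
$$G(u)=\big(\im x(u),\,\im y(u)\big)/\im u$$
extends continuously to the closed upper half-disc and equals $(x',y')$ on the diameter. For an immersion $f$ close to $f_0$, it has no zeros on the boundary. The contribution $s_i$ of the half-disc to $s(f)$ is the winding number of $G$ along the boundary, modulo $2$.

Compute this number by counting intersections with the negative horizontal ray. The semicircle contributes a parity independent of $f$. The diameter contributes the number of real zeros of $y'$ at which $x'<0$. Therefore $(-1)^{s_i}\sign R_i$ is independent of $f$. The contribution to $s(f)$ from outside the half-discs is also independent of $f$, since $f_0$ is an immersion along the rest of the real circle.
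\proofend

By Lemma \ref{lor}, the pull-back of a local orientation of $\R B$, multiplied by $w$, extends to an orientation of $\R\M$. So, for an open subset of $\R\M$ that is proper over a ball in $\R B$, the sum of the signs $w(f)$ over a regular fiber is a mapping degree, and it does not depend on the fiber.

\begin{lemma}\label{lwall}
Let $\bp^*$ lie outside a certain nowhere dense algebraic subset of a wall $B_I$. Then $\Ev^{-1}(\bp^*)$ contains finitely many reducible curves. Each of them consists of two immersions $f_1,f_2$, carrying the labels $I$ and $I^c$, glued at one of their intersection points. All intersection points of $f_1$ and $f_2$ are transversal. The map $\Ev$ is \'etale at such a curve. If $u,v$ are local coordinates on the two components at the node, and the node is smoothed as $uv=\tau$, then
\begin{equation}\frac{\partial\eps}{\partial\tau}=\Omega\big(f_1'(0),f_2'(0)\big)\ .\label{etau}\end{equation}
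\end{lemma}

{\bf Proof.} We may assume that $\bp^*$ lies on no other wall, so a reducible curve has one node. Let $\M_I$ and $\M_{I^c}$ be the spaces $\M$ for the two sets of labels. If the vectors $\ba_j$, $j\in I$, are collinear, then $\M_I$ is empty unless $|I|=2$; for $|I|=2$ it consists of the translates of a subtorus, and its evaluation map is an isomorphism.

Both $\M_I\times\M_{I^c}$ and $B_I$ have dimension $m-2$. By Lemma \ref{lor} and Sard's theorem, a generic $\bp^*$ has finitely many preimages $(f_1,f_2)$, and they are pairs of immersions. Moving $f_1$ by $(\C^*)^2$, resp. $PGL_3$, and using Kleiman's transversality theorem, we see that the non-transversal pairs are nowhere dense. So they do not occur over a generic $\bp^*$. It follows that the divisor $\tau=0$ is \'etale over $B_I$ at our curve, and it remains to prove (\ref{etau}).

In coordinates on $X$ centered at the image of the node, a smoothing family has the form $f_1(u)+f_2(v)+O(uv)$. Substitute $v=\tau/u$. The first order variation $\xi$ of the first component is then $f_2'(0)/u$ plus a holomorphic term. The form $\Omega(\xi,df_1)$ has residue $\Omega(f_2'(0),f_1'(0))$ at the node and residues $\partial\zeta_j/\partial\tau$ at the points $z_j$, $j\in I$. It has no other poles, so the residue theorem gives (\ref{etau}).
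\proofend

We call $\bp\in\R B$ {\it generic} if it lies on no wall and is a regular value of $\Ev$. When $X=\PP^2$ and $E$ is a smooth cubic or the coordinate triangle, we also require all curves in $\Ev^{-1}(\bp)$ to be nodal. This is a generic condition, because a general rational plane curve is nodal. We denote by ${\mathcal C}(\bp)$ the finite set of real curves in $\Ev^{-1}(\bp)$.

\subsection{Chord diagrams of real curves}

A {\it chord diagram} $D$ is a partition of a finite subset of an oriented circle into pairs, called {\it chords}. Two chords {\it cross} if their endpoints alternate. We write $\cro(D)$ for the number of crossing pairs.

Cut $\R X$ along $\R E$. In case (T) we get the four closed quadrants, each of which is a disc. In case (C) the curve $\R E$ is a pseudo-line, and we get one disc. We call these discs {\it regions}, and we orient each of them by $\Omega$. Every real point $p_j$ gives two points on the boundaries of the regions, one for each side of $\R E$.

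The real marked points cut the real locus of the normalization of a real curve $C$ into arcs. Each arc is mapped to a region and joins two of the boundary points just described. Thus $C$ defines a chord diagram $D_Q(C)$ in every region $Q$. The definition also applies to reducible curves, where we ignore real circles without marked points. Since the points $p_j$ are distinct, the diagrams are locally constant on $\R\M$. Put $\cro(C)=\sum_Q\cro(D_Q(C))$.

\begin{lemma}\label{ltaut}
Every $C\in\R\M$ satisfies $\cro(C)\le\delta$. If $\cro(C)=\delta$, then
\begin{enumerate}
\item[(1)] each singular point of $C$ consists of smooth, pairwise transversal, real branches; in particular, $C$ is immersed and $w(C)=1$;
\item[(2)] no other curve in $\R\M$ has the same configuration $\bp$ and the same chords.
\end{enumerate}
\end{lemma}

We call the curves with $\cro(C)=\delta$ {\it taut}.

\medskip

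{\bf Proof.} Two arcs in a disc with alternating endpoints must meet. So each crossing pair of chords gives its own pair of real branches at a singular point. The $\delta$-invariant of a singular point is the sum of the $\delta$-invariants of its branches and of their pairwise intersection numbers, and the $\delta$-invariants of all singular points add up to $\delta$. This gives the inequality and (1).

Suppose that $C'\ne C$ has the same chords. For each crossing pair $a,b$, the arc $a$ of $C$ meets the arc $b$ of $C'$, and the arc $b$ of $C$ meets the arc $a$ of $C'$. Together with the points $p_j$, this gives $C\cdot C'\ge2\delta+m$. But $C\cdot C'=2\delta+m-2$ by the adjunction formula.
\proofend

\section{Refined count of real rational curves}

\subsection{Refined multiplicity of a chord diagram}

Let $a,b$ be crossing chords of $D$. Their endpoints can be paired in two other ways, and we call the resulting diagrams the {\it smoothings} of the pair. We denote by $D_{ab}$ the smoothing in which each endpoint of $a$ is joined to the endpoint of $b$ that follows it along the circle. The other smoothing is $D_{ba}$.

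The four endpoints divide the circle into four intervals. The new chords of a smoothing join the ends of two opposite intervals, which we call {\it capped}. A third chord has as many crossings with the new chords as with $a$ and $b$, unless it joins the two uncapped intervals, in which case it loses two. Hence
\begin{equation}\text{a smoothing lowers $\cro$ by }\ 1+2\cdot\#\{\text{chords joining the uncapped intervals}\}\ .\label{edrop}\end{equation}

Fix the set of endpoints. A {\it gap} is a component of its complement in the circle. For a gap $x$, define a linear operator $H_x$ on the vector space spanned by the diagrams: $H_xD$ is the sum, over all crossing pairs of $D$, of the smoothing in which $x$ lies in an uncapped interval. If the endpoints are numbered starting from $x$, this means that
$$H_xD=\sum_{\substack{i<j<k<l\\ (ik),\,(jl)\in D}}\big(D\ \text{with}\ (ik)(jl)\ \text{replaced by}\ (ij)(kl)\big)\ .$$
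Let $\Sigma$ be the linear functional equal to $1$ on every diagram. We define the {\it refined multiplicity} of $D$ by
\begin{equation}P(D;t)=\Sigma\big(e^{tH_x}D\big)=\sum_{n\ge0}\frac{t^n}{n!}\,\Sigma(H_x^nD)\ .\label{eP}\end{equation}
For the empty diagram, $P=1$.

\begin{proposition}\label{ptrace}
(1) The polynomial $P(D;t)$ does not depend on the gap $x$.

(2) It has constant term $1$ and degree $\cro(D)$. The integer $v(D)=\Sigma(H_x^{\cro(D)}D)$ is positive.

(3) For every chord $a$ of $D$,
\begin{equation}\sum_{b\ \text{\rm crosses}\ a}\big(P(D_{ab};t)-P(D_{ba};t)\big)=0\ .\label{etrace}\end{equation}
\end{proposition}

The proof is given in Section \ref{scomm}.

\subsection{Invariance of the refined count}\label{sinv}

Introduce a variable $t_Q$ for each region $Q$, and write $\bt=(t_Q)$.

\begin{theorem}\label{tmain}
In both cases (T) and (C), the polynomial
\begin{equation}W(\bp;\bt)=\sum_{C\in{\mathcal C}(\bp)}w(C)\prod_QP\big(D_Q(C);t_Q\big)\label{eW}\end{equation}
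is the same for all generic configurations $\bp$ in a connected component of $\R B$.
\end{theorem}

The proof is completed in Section \ref{swall}.

The constant term of $W$ is Welschinger's signed count. In case (C), omit a real point of $\bp$. Every rational curve of degree $d$ through the other $3d-1$ points passes through the omitted one, and all these curves are irreducible and nodal. So the constant term is the usual Welschinger invariant of the plane.

By Lemma \ref{ltaut} and Proposition \ref{ptrace}(2), the total degree of $W$ is at most $\delta$. Only taut curves contribute in degree $\delta$, and all of them have sign $+1$. We obtain invariants without signs.

\begin{corollary}\label{cpos}
Let $c=(c_Q)$ be nonnegative integers with sum $\delta$. Let ${\mathcal T}_c(\bp)$ be the set of curves $C\in{\mathcal C}(\bp)$ with $\cro(D_Q(C))=c_Q$ for all $Q$. Then the sum of positive integers
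$$\sum_{C\in{\mathcal T}_c(\bp)}\ \prod_Qv\big(D_Q(C)\big)$$
is the same for all generic $\bp$ in a component of $\R B$. In particular, if some configuration in this component lies on a taut curve with crossing numbers $c$, then every generic one does.
\end{corollary}

{\bf Proof.} The sum is the coefficient of $\prod_Qt_Q^{c_Q}/c_Q!$ in $W$. A taut curve is immersed, so by Lemma \ref{lor} it persists when its configuration is moved to a nearby generic one.
\proofend

\subsection{Proof of the invariance: Commuting operators}\label{scomm}

\begin{lemma}\label{lcomm}
If the gaps $x,x'$ are adjacent, then $H_xH_{x'}=H_{x'}H_x$.
\end{lemma}

{\bf Proof.} A term of $H_{x'}H_xD$ results from two successive smoothings. The two chords created by the first smoothing do not cross. Hence the two smoothings involve either four or three chords of $D$. In the first case they can be performed in either order, and such terms cancel in the commutator.

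The terms that involve a given triple of chords can be computed in the diagram formed by this triple, since the other chords are left unchanged. In that diagram $x$ and $x'$ lie in the same gap or in adjacent gaps. So it is enough to treat diagrams of three chords. Both products vanish on a diagram with at most one crossing. Up to rotation, the remaining diagrams are
$$A=(13)(25)(46),\qquad T=(14)(25)(36)\ .$$

Write $H_i$ for the operator of the gap between $i$ and $i+1$, modulo $6$. The definition of these operators is compatible with rotations and reflections. So we may assume that the endpoint separating $x$ from $x'$ is $1$ or $2$ for the diagram $A$, and $1$ for the diagram $T$. We have
\begin{align*}
H_6A&=(12)(35)(46)+(13)(24)(56)\ ,\\
H_1A&=(15)(23)(46)+(13)(24)(56)\ ,\\
H_2A&=(12)(35)(46)+(13)(26)(45)\ ,
\end{align*}
and therefore
\begin{align*}
H_1H_6A=H_6H_1A&=(12)(34)(56)+(14)(23)(56)\ ,\\
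H_2H_1A=H_1H_2A&=(12)(34)(56)+(16)(23)(45)\ .
\end{align*}
Up to diagrams without crossings, $H_6T=A$ and $H_1T=(15)(24)(36)$. Hence
$$H_1H_6T=H_6H_1T=(15)(23)(46)+(13)(24)(56)\ .$$
This covers all cases.
\proofend

\begin{lemma}\label{lcover}
Color the chords of $D$ in any way, and suppose that two chords of different colors cross. Then some crossing pair of chords of different colors has a smoothing that lowers $\cro$ by exactly one.
\end{lemma}

{\bf Proof.} Consider all intervals of the circle that join an endpoint of a chord $a$ to an endpoint of a chord $b$, where $a$ and $b$ cross and have different colors. Choose such an interval $J$ containing the least number of endpoints. It is one of the four intervals determined by $a$ and $b$. Take the smoothing in which $J$ is uncapped. A chord joining $J$ to the opposite interval would cross both $a$ and $b$, and would differ in color from one of them. This would give an interval with fewer endpoints than $J$. So there is no such chord, and (\ref{edrop}) applies.
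\proofend

{\bf Proof of Proposition \ref{ptrace}.} We have $\Sigma(H_xD)=\cro(D)$ for every $x$, and so $\Sigma H_x=\Sigma H_{x'}$. For adjacent $x,x'$ and all $k,l\ge0$, Lemma \ref{lcomm} gives
\begin{equation}\Sigma H_x^kH_{x'}^l(H_x-H_{x'})=\Sigma(H_x-H_{x'})H_x^kH_{x'}^l=0\ .\label{ekey}\end{equation}
It follows that $\Sigma H_x^n=\Sigma H_{x'}^n$ for all $n$, which proves (1).

Let $x$ be the gap just before an endpoint of $a$, and $x'$ the gap just after it. A crossing pair not containing $a$ contributes equally to $H_xD$ and $H_{x'}D$. A pair $a,b$ contributes $D_{ab}$ to the former and $D_{ba}$ to the latter. Thus
\begin{equation}(H_x-H_{x'})D=\sum_{b\ \text{crosses}\ a}(D_{ab}-D_{ba})\ ,\label{ediff}\end{equation}
and (3) follows from (\ref{ekey}) with $l=0$.

By (\ref{edrop}), $\deg P(D;t)\le\cro(D)$. If $\cro(D)>0$, apply Lemma \ref{lcover} with all colors different. It gives a smoothing $D'$ with $\cro(D')=\cro(D)-1$. By (1), we may choose $x$ in an interval that is uncapped in this smoothing. Then $v(D)\ge v(D')$, and (2) follows by induction.
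\proofend

\subsection{Proof of the invariance: Crossing a wall}\label{swall}

The weight $\prod_QP(D_Q(C);t_Q)$ is locally constant on $\R\M$. By Lemmas \ref{lproper} and \ref{lor}, the polynomial $W(\bp;\bt)$ is locally constant away from the walls.

If $\iota(I)\ne I$, then also $\iota(I)\ne I^c$, because $\iota$ has a fixed point. A real point of $B_I$ then lies on a second wall $B_{\iota(I)}$, and such points form a set of codimension at least two. It is therefore enough to compare the two sides of a wall $B_I$ with $\iota(I)=I$, near a real point $\bp^*$ satisfying Lemma \ref{lwall}. There the function $\eps$ in (\ref{eeps}) is real on $\R B$.

Over a small ball around $\bp^*$, each real reducible curve lies on a sheet of $\R\oM$ that is mapped diffeomorphically onto the ball. The rest of the preimage of the ball lies in $\R\M$ and is proper over it, so it contributes equally on both sides. A real reducible curve is given by a pair of real curves $f_1,f_2$ and an intersection point $\nu$ of their parameterized real loci. Fix $f_1$ and $f_2$. We shall show that the sheets of all points $\nu$ together contribute equally for $\eps>0$ and $\eps<0$.

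\smallskip
{\it (1) Signs.} Every smoothed curve has the sign $w(f_1)w(f_2)$. Indeed, near $\nu$ it is the embedded curve $uv=\tau$, on which only real parameter values are mapped to $\R X$. Away from $\nu$, its upper half is close to the union of a half of $f_1$ and a half of $f_2$.

\smallskip
{\it (2) Diagrams.} If $f_1$ or $f_2$ has no real marked point, the two smoothings at any $\nu$ have the same diagrams, and there is nothing to prove. Otherwise, orient the real loci of $f_1$ and $f_2$, and choose real coordinates $u,v$ that increase in the positive directions.

Fix a region $Q$ and put $D=D_Q(f_1\cup f_2)$. Let $\nu\in Q$ lie on an arc $a$ of $f_1$ going from $a^-$ to $a^+$, and on an arc $b$ of $f_2$ going from $b^-$ to $b^+$. Smoothing at $\nu$ does not change the diagrams in the other regions. In $Q$ it replaces the chords $a,b$ by
$$(a^+b^+)(a^-b^-)\quad\text{if}\ \tau>0,\qquad(a^+b^-)(a^-b^+)\quad\text{if}\ \tau<0\ .$$
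Call the resulting diagrams $D'$ and $D''$. They depend on $a$ and $b$, but not on $\nu$.

\smallskip
{\it (3) Summation.} By (\ref{etau}), $\sign\tau$ is $\sign\eps$ times the local intersection sign of $a$ and $b$ at $\nu$. Hence the points $\nu\in a\cap b$ contribute
$$(a\cdot b)\big(P(D';t_Q)-P(D'';t_Q)\big)$$
to the difference between the sides $\eps>0$ and $\eps<0$. Here we omit a factor that does not depend on $a$ and $b$, and $a\cdot b$ is the algebraic intersection number in the disc $Q$.

If the chords do not cross, then $a\cdot b=0$. If $a\cdot b=1$, the cyclic order of the endpoints is $a^+,b^+,a^-,b^-$, so $D'=D_{ab}$ and $D''=D_{ba}$. If $a\cdot b=-1$, then $D'=D_{ba}$ and $D''=D_{ab}$. The total contribution of $Q$ is therefore proportional to
$$\sum_{a\in f_1}\ \sum_{\substack{b\in f_2\\ b\ \text{crosses}\ a}}\big(P(D_{ab};t_Q)-P(D_{ba};t_Q)\big)\ .$$
The summand is antisymmetric in $a$ and $b$. So we may let $b$ run over the chords of $f_1$ as well, without changing the total. Each inner sum then vanishes by (\ref{etrace}). Theorem \ref{tmain} is proved.
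\proofend

\subsection{Compatibility with the quantum index}\label{sq}

Consider case (T) with $\iota={\rm id}$. Fix generic positive numbers $\rho_1,...,\rho_m$ with product $1$. Following \cite{Mi}, consider all real curves with $|\mu_j|=\rho_j$ for all $j$, each equipped with an orientation of $\R\PP^1$. If the marked points of such a curve $C$ occur in the cyclic order $\sigma(1),...,\sigma(m)$, put
$$k(C)=\frac12\sum_{i<j}\ba_{\sigma(i)}\wedge\ba_{\sigma(j)}\ \in\ \frac m2+\Z\ .$$
This is the area enclosed by the index diagram of $C$. By \cite[Theorem 3]{Mi} it is the quantum index, up to the orientation convention.

The folding $(x,y)\mapsto(|x|,|y|)$ takes the arcs of $C$ to $m$ oriented arcs in the positive quadrant. At each of $m$ boundary points, one arc arrives and one departs. Replace each such point by two adjacent points, the first for the arrival and the second for the departure. We get a diagram $D^+(C)$ that is {\it alternating}: every chord joins an odd endpoint to an even one.

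For two crossing chords of an alternating diagram, exactly one smoothing is alternating, namely the one that respects the orientations of the chords. Denote it by $D^{ab}=D^{ba}$. Let $H_x^+D$ be the sum of the alternating terms of $H_xD$, and put $P^+(D;t)=\Sigma(e^{tH_x^+}D)$.

\begin{theorem}\label{tq}
The polynomial $P^+(D;t)$ does not depend on $x$, and
$$R_\Delta(q,t)=\frac14\sum_C(-1)^{k(C)+m/2}\,w(C)\,q^{k(C)}\,P^+\big(D^+(C);t\big)$$
depends only on $\Delta$.
\end{theorem}

Up to an overall sign, $R_\Delta(q,0)$ is Mikhalkin's invariant. It equals $(q^{1/2}-q^{-1/2})^{m-2}$ times the Block-G\"ottsche invariant with boundary constraints \cite[Theorems 2 and 7]{Mi}.

\medskip

{\bf Proof.} A non-alternating smoothing of an alternating diagram has one odd-odd and one even-even chord. These two chords do not cross, so a second smoothing cannot restore alternation. Hence $H^+_{x'}H^+_xD$ is the alternating part of $H_{x'}H_xD$, and Lemma \ref{lcomm} holds for the operators $H_x^+$. The alternating part of (\ref{ediff}) reads
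$$(H^+_x-H^+_{x'})D=-\sum_b(a\cdot b)D^{ab}\ .$$
Each side of $a$ contains as many arrivals as departures, so $\sum_ba\cdot b=0$. Thus $\Sigma H^+_x=\Sigma H^+_{x'}$. As in (\ref{ekey}), it follows that $P^+$ does not depend on $x$ and that
\begin{equation}\sum_b(a\cdot b)\,P^+(D^{ab};t)=0\qquad\text{for every chord}\ a\ .\label{etraceplus}\end{equation}

Up to relabeling, the admissible vectors $(\log\rho_j)$ form a convex set. So, as in Section \ref{swall}, we only need to cross a wall $\prod_{j\in I}\rho_j=1$. The oriented smoothed curves correspond to triples $(f_1,f_2,\nu)$ with $f_1$ and $f_2$ oriented, where in positively oriented coordinates one takes $\tau<0$. By (\ref{etau}), the side of the wall on which this curve occurs is determined by the intersection sign at $\nu$. Its Welschinger sign is $w(f_1)w(f_2)$. Its index is $k(f_1)+k(f_2)$, since $I$ is balanced.

The group $\{\pm1\}^2$ of sign changes preserves $\Omega$, $w$, $k$ and the folded arcs. As $g$ runs over this group, the points $\nu$ of the pairs $(f_1,gf_2)$ run over all intersection points of the folded arcs of $f_1$ and $f_2$. Their total contribution to the jump is proportional to
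$$\sum_{a\in f_1}\sum_{b\in f_2}(a\cdot b)\,P^+(D^{ab};t),\qquad D=D^+(f_1\cup f_2)\ .$$
This vanishes by antisymmetry and (\ref{etraceplus}).
\proofend

\section{Plane rational curves with only hyperbolic nodes}

In this section $X=\PP^2$, $d\ge1$ and $\delta=\frac{(d-1)(d-2)}2$. The curve $E$ is either a smooth cubic with connected real part or the triangle $x_1x_2x_3=0$. In the second case, $Q_0$ denotes the positive quadrant. For $i=1,2,3$, we denote by $Q_i$ the quadrant in which the sign of $x_i$ differs from the signs of the other two coordinates.

\begin{theorem}\label{texist}
(1) Let $E$ be a smooth real cubic with connected real part, and let $0\le s\le d$. Every generic subset of $E$ consisting of $3d-1-2s$ real points and $s$ pairs of conjugate points lies on a real rational curve of degree $d$ with $\delta$ hyperbolic nodes.

(2) Let $E$ be the coordinate triangle. Every generic Menelaus configuration of $3d$ real points, $d$ on each line, lies on such a curve.

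(3) Suppose in addition that no point of the configuration in (2) lies on $\partial Q_0$. Then, for any nonnegative integers with $c_1+c_2+c_3=\delta$, there is such a curve with exactly $c_i$ nodes in $Q_i$. In particular, the configuration lies on at least $\binom{\delta+2}2$ real rational curves with only hyperbolic nodes.
\end{theorem}

By a {\it taut arrangement} we mean a nodal plane curve $A$ of degree $d$ with the following properties:
\begin{itemize}
\item it meets $E$ in $3d$ distinct smooth points of $E$;
\item its components are real rational curves, each having a real point on $E$;
\item $\cro(A)$ equals the number of nodes of $A$.
\end{itemize}
The last condition means that the nodes correspond bijectively to the crossing pairs of chords. An irreducible taut arrangement is a taut curve.

\begin{lemma}\label{lsmooth}
Suppose that two different components of a taut arrangement $A$ meet in a region $Q$. Then one can smooth a node in $Q$ that joins two different components, keeping all other nodes, so that the result is again a taut arrangement.
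\end{lemma}

{\bf Proof.} Color the chords in $Q$ by the components, and choose a pair of chords and a smoothing by Lemma \ref{lcover}. By Brusotti's theorem \cite{Br}, a hyperbolic node of a real nodal plane curve can be smoothed in either of the two real ways by a small perturbation that keeps the other nodes. This merges two rational components into one rational component. It lowers both $\cro$ and the number of nodes by one.
\proofend

{\bf Proof of Theorem \ref{texist}.} Repeated use of Lemma \ref{lsmooth} turns a taut arrangement into a taut curve with a nearby configuration. By Corollary \ref{cpos} and Lemma \ref{ltaut}, for (1) and (2) it is enough to find one taut arrangement in each component of the space of configurations, up to relabeling. Note that a generic union of $d$ real lines is taut: two lines meet exactly once, so the two chords through their common point cross.

\smallskip
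{\it (1) The smooth cubic.} The $3d-1$ given points determine the last point of a Menelaus configuration, and that point is real. We claim that the unordered Menelaus configurations with $s$ pairs and $r=3d-2s\ge1$ real points form a connected space. Indeed, the pairs are $s$ distinct points of the connected surface $(E\setminus\R E)/{\rm conj}$. They prescribe the sum of the real points in $\R E\cong\R/\Z$. An $r$-element subset of $\R/\Z$ with sum $\theta$ modulo $1$ has a unique lift $\theta_1<...<\theta_r<\theta_1+1$ with $\sum\theta_i=\theta$, and these lifts form an open simplex. This proves the claim.

Now take $s$ generic real lines with one real point on $E$, and $d-s$ generic real lines with three real points on $E$.

\smallskip
{\it (2) The triangle.} Let $k_i$ be the number of points on the side $x_i=0$ of $Q_0$; these are the points with $\mu_j>0$. By the Menelaus relation, $K=k_1+k_2+k_3$ is even. Up to relabeling, the triple $(k_1,k_2,k_3)$ determines the component of $\R B$, because the remaining conditions on the numbers $\log|\mu_j|$ are linear.

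A line has one of the triples $(0,0,0)$, $(0,1,1)$, $(1,0,1)$, $(1,1,0)$. So $(k_1,k_2,k_3)$ is realized by $d$ lines if $K\le2d$ and $2k_i\le K$ for all $i$. Changing the sign of $x_i$ replaces the other two numbers $k_j$ by $d-k_j$, and this turns the inequality $2k_i>K$ into $K>2d$. It remains to treat the case $K>2d$.

For $i=1,2,3$, take $d-k_i$ generic lines close to the line $3x_i=x_1+x_2+x_3$. They meet the two sides of $Q_0$ other than $x_i=0$. Take also $K/2-d$ ellipses
$$\sqrt{\alpha_1x_1}\pm\sqrt{\alpha_2x_2}\pm\sqrt{\alpha_3x_3}=0\ ,$$
with generic $(\alpha_1,\alpha_2,\alpha_3)$ close to $(1,1,1)$. They are inscribed in $Q_0$. Enlarge each of them slightly, so that it meets every side of $Q_0$ twice near the former point of contact. The union has degree $d$ and the required triple. To see that it is taut, we check that each pair of components has as many crossing pairs of chords as B\'ezout's theorem allows.

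Each line separates one contact point of each ellipse from the other two. So its chord in $Q_0$ crosses two chords of the ellipse. The positions of the contact points along the oriented sides of $Q_0$ are measured by
\begin{equation}\lambda=\Big(\log\frac{\alpha_2}{\alpha_3},\ \log\frac{\alpha_3}{\alpha_1},\ \log\frac{\alpha_1}{\alpha_2}\Big)\ ,\label{elam}\end{equation}
and the three entries sum to zero. Hence, of two ellipses $F$ and $G$, one comes first on two sides and the other on the third. Up to symmetry, the contact points have the cyclic order $F,G,F,G,G,F$, which gives four crossing pairs.

\smallskip
{\it (3) Prescribed quadrants.} Here $k_1=k_2=k_3=0$. We use lines $\sum\alpha_ix_i=0$ with all $\alpha_i>0$, and we encode them by the vectors (\ref{elam}). The coordinates of the intersection point of two such lines have the same signs as the entries of $\lambda-\lambda'$. Give a pair of lines the color $i$ if they meet in $Q_i$.

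Suppose that $l$ generic lines are given. A new line with $\lambda=(\theta,N,-N-\theta)$ and $N\gg0$ forms $l$ new pairs, of colors $2$ and $3$. By varying $\theta$, we can divide them between these two colors in any proportion. The same holds for any two colors.

Write a word of length $\delta=1+2+...+(d-2)$ that consists of three blocks of the letters $1,2,3$, of lengths $c_1,c_2,c_3$, with a longest block in the middle. Cut it into consecutive pieces of lengths $1,2,...,d-2$. A piece containing all three letters would have length at least $\delta/3+2$, which exceeds $d-2$. So each piece has at most two different letters. Adding lines one at a time, we obtain $d-1$ lines with exactly $c_i$ pairs of color $i$.

Add a last line with $\lambda$ close to $(2N,-N,-N)$, where $N\gg0$. It meets all the others in $Q_1$. Now apply Lemma \ref{lsmooth} in the region $Q_1$, $d-1$ times. This is possible: while the curve is reducible, one of the original nodes on the last line still joins two different components. The result is a taut curve with $c_i$ crossing pairs in $Q_i$, and Corollary \ref{cpos} completes the proof.
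\proofend

\section{Examples}

{\it (1) Multiplicities.} Directly from (\ref{eP}),
\begin{gather*}
P\big((13)(24)\big)=1+t,\qquad P\big((13)(25)(46)\big)=1+2t+t^2,\\
P\big((14)(25)(36)\big)=1+3t+t^2+\tfrac13t^3\ .
\end{gather*}
A diagram made of three separate crossing pairs has $P=(1+t)^3$. So $P$ is not a function of the number of crossings. This diagram has $v=6$, while $(14)(25)(36)$ has $v=2$.

\medskip
{\it (2) A vanishing Welschinger number.} Let $\Delta=\{(\pm1,\pm1)\}$, so that $\delta=1$. For $\kappa>0$ with $\kappa\ne1$, the curves
$$x+x^{-1}+\kappa(y+y^{-1})=c$$
form the pencil through a real Menelaus configuration. Its rational members have $c=\pm2\pm2\kappa$. For $c=\pm(2+2\kappa)$ the node is solitary, and each curve contributes $-1$. For $c=2-2\kappa$, put $x=e^u$ and $y=-e^v$. The equation becomes $\sinh\frac u2=\pm\sqrt\kappa\sinh\frac v2$, which describes two crossing arcs in the quadrant $Q=\{x>0>y\}$. The case $c=2\kappa-2$ is symmetric, with the opposite quadrant $Q'$. Hence
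$$W=(1+t_Q)+(1+t_{Q'})-2=t_Q+t_{Q'}\ .$$
The Welschinger number is zero, whereas $W$ forces all four complex solutions to be real.

\medskip
{\it (3) Cubics.} In case (C) with $d=3$ and nine real points, a rational cubic is taut exactly when it has a hyperbolic node whose loop passes through a base point. These are the {\it distinguished} cubics of the pencil, and there are always eight of them (see \cite{FT}). Thus $W=8+8t$. Corollary \ref{cpos} extends the constancy of this number to all degrees.

\end{document}
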